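\documentclass[11pt]{article}
\usepackage{a4wide,amsmath,amssymb,hyperref}
\newenvironment{proof}{\vspace{1ex}\noindent{\bf Proof:}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newenvironment{proofof}[1]{\vspace{1ex}\noindent{\bf Proof of #1:}}{\hspace*{\fill}$\blacksquare$\vspace{1ex}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\Pee}{{\mathbb P}}
\newcommand{\Pq}{{\mathbf P}}
\newcommand{\Ee}{{\mathbb E}}
\newcommand{\Zed}{{\mathbb Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\gw}{g_{\rm w}}
\newcommand{\gb}{g_{\rm b}}
\newcommand{\ub}{\bar u}
\newcommand{\vb}{\bar v}
\DeclareMathOperator{\rise}{rise}
\DeclareMathOperator{\fall}{fall}
\DeclareMathOperator{\sd}{sd}

\title{The critical exponent for striped percolation equals $(3-\sqrt5)/2$}
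\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Divide the square lattice into vertical stripes of width $M$, and let bond percolation be supercritical in a stripe with probability $p$ and subcritical otherwise. This is a lattice version of confetti percolation on a striped floor. We determine its critical behaviour for all large $M$. The percolation probability vanishes at $p_c$ and equals $(p-p_c)^{\beta+o(1)}$ above it, where $\beta=(3-\sqrt5)/2$. At $p_c$ the one-arm probability is $n^{-\beta/2+o(1)}$ across the stripes and $(\log n)^{-\beta+o(1)}$ along them, and crossing probabilities of $n\times e^{s\sqrt n}$ rectangles converge to an explicit limit. No symmetry between the two phases is needed. When there is one, $p_c=1/2$. This confirms, for wide stripes, the prediction of Juh\'asz and Igl\'oi that such models are governed by Fisher's infinite-randomness fixed point. The proof uses the recently established Kozma--Nitzan inequality.
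\end{abstract}

\section{Introduction and statement of results}

Picture a floor painted with parallel stripes of equal width, each of them black with probability $p$ and white otherwise. Equal amounts of black and white confetti fall on it for a limited time, so that the paint still shows through in places. On each stripe the colour of the paint has the upper hand. We ask which colour wins on the floor as a whole, and what the picture looks like when neither does.

We work with the following lattice model. Fix $0<q_-<1/2<q_+<1$ and a positive integer $M$. The {\em stripes} are the sets $[jM,(j+1)M)\times{\mathbb R}$ with $j\in\Zed$. Independently, each stripe is {\em dark} with probability $p$ and {\em light} otherwise. Given the stripes, the edges of $\Zed^2$ are coloured independently. An edge is {\em black} with probability $q_+$ if its midpoint lies in a dark stripe, and with probability $q_-$ if it lies in a light one. An edge of the dual lattice is {\em white} if the edge that it crosses is not black. If each piece of confetti covers one edge, and pieces land on each edge at rate one during a time $t$, then the floor described above gives $q_\pm=(1\pm e^{-t})/2$.

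We write $\Pee_p$ for the joint law of stripes and colours. Let $\Cscr$ be the black cluster of the origin, and put
\[ \theta(p):=\Pee_p(|\Cscr|=\infty),\qquad p_c:=\inf\{p:\theta(p)>0\},\qquad \beta:=\frac{3-\sqrt5}{2}. \]

\begin{theorem}\label{thm:main}
For all $q_-,q_+$ there is an $M_0$ such that the following hold for every $M\ge M_0$.
\begin{enumerate}
\item[{\bf(a)}] We have $0<p_c<1$ and $\theta(p_c)=0$. If $q_-+q_+=1$ then $p_c=1/2$.
\item[{\bf(b)}] As $p\downarrow p_c$ we have $\theta(p)=(p-p_c)^{\beta+o(1)}$.
\item[{\bf(c)}] As $n\to\infty$ we have
\[ \Pee_{p_c}\big(\Cscr\text{ meets }\{|x|\ge n\}\big)=n^{-\beta/2+o(1)},\qquad
\Pee_{p_c}\big(\Cscr\text{ meets }\{|y|\ge n\}\big)=(\log n)^{-\beta+o(1)}. \]
\end{enumerate}
\end{theorem}

The next result plays the part that Cardy's formula plays in homogeneous percolation.

\begin{theorem}\label{thm:cross}
For $M\ge M_0$ there is a $\sigma>0$ such that, for every $s>0$,
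\[ \lim_{n\to\infty}\Pee_{p_c}\big([0,n]\times[0,e^{s\sqrt n}]\text{ has a black horizontal crossing}\big)
=\frac4\pi\sum_{k\ge0}\frac{(-1)^k}{2k+1}\,e^{-(2k+1)^2\pi^2\sigma^2/(8s^2)}. \]
\end{theorem}

Benjamini and Schramm~\cite{BS} asked whether confetti percolation has critical probability $1/2$. Hirsch~\cite{Hirsch} proved this for squares and M\"uller~\cite{Muller} for disks, and more general leaves are treated in~\cite{ATT,GR}. The proofs of Hirsch and M\"uller combine box-crossing estimates with a sharp threshold theorem. Such homogeneous models are expected to share the critical behaviour that Smirnov~\cite{Smirnov} established on the triangular lattice, and a recent preprint~\cite{OpenAI} proves Cardy's formula for Voronoi percolation. Stripes lead to a different universality class. By Theorem~\ref{thm:cross}, even the box-crossing estimates fail, for every fixed aspect ratio.

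Striped disorder goes back to the work of McCoy and Wu~\cite{MW} on the Ising model. Fisher~\cite{Fisher} analysed the corresponding quantum chain by a non-rigorous renormalisation, which led him to the exponent $\beta$ and to the scaling $\log(\text{height})\approx\sqrt{\text{width}}$. Senthil and Majumdar~\cite{SM} argued that the same behaviour occurs in Potts chains, and Juh\'asz and Igl\'oi~\cite{JI} predicted it for percolation. Rigorous work on percolation in striped environments has mostly concerned the existence and location of the phase transition; see for instance~\cite{CK,Hoffman,KSV,DHKS}. Collin, Giacomin and Hu~\cite{CGH} verified Fisher's picture for the continuum random field Ising chain. We know of no earlier proof of these exponents for a percolation model. Our results have two limitations: the stripes have to be wide, and confetti in the continuum is not covered. We return to both in Section~\ref{sec:other}.

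\medskip
{\bf Overview of the paper and the main ideas in the proof.}
For an interval $I$ of columns, let $e^{u(I)}$ be the height over which a black path typically survives inside $I$, and define $v(I)$ in the same way for white. Fisher's picture amounts to saying that there is a function $S$, the {\em potential}, whose largest rise on $I$ is $u(I)$ and whose largest fall on $I$ is $v(I)$, and that $S$ looks like a Brownian motion. One cannot obtain $S$ by adding up contributions of single stripes, because the errors would grow linearly and the signal only like a square root.

We construct $S$ from $u$ and $v$ themselves. Section~\ref{sec:prelim} collects notation and results from the literature. In Section~\ref{sec:three} we prove three inequalities for $u$ and $v$. They hold for every arrangement of the stripes, with an error that is logarithmic in the width. This is where the Kozma--Nitzan inequality enters. In Section~\ref{sec:potential} we show that these inequalities force the existence of an almost unique potential. Its error depends only on the number of {\em large} oscillations. Section~\ref{sec:random} bounds this number by induction over scales, and couples $S$ with a Brownian motion. In Section~\ref{sec:proofs} we deduce both theorems, using a persistence exponent for Brownian motion computed by Cheliotis. Two elementary lemmas are proved in the appendices.

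\section{Notation and preliminaries\label{sec:prelim}}

Constants $c,C>0$ may change from line to line. Until $M$ is fixed in Section~\ref{sec:random}, they depend only on $q_\pm$ and on any parameters shown as subscripts. We write $\Pq$ for the law of the colours given the stripes. It is a product measure that is invariant under vertical translations. The colours are increasing functions of independent random variables, so Harris' inequality holds under $\Pee_p$.

We give the dual vertex $(x-\frac12,y-\frac12)$ the label $(x,y)$, and we use labels whenever we speak of white paths. Both colours then live on $\Zed^2$. Unless stated otherwise, intervals have integer endpoints, and non-integer heights are rounded. Planar duality gives the following two facts.
\begin{itemize}
\item[{\bf(D1)}] If one colour has no horizontal crossing of $I\times[0,T]$, the other has a vertical crossing.
\item[{\bf(D2)}] If one colour crosses $[a,c]\times[y,y']$ horizontally, then no path of the other colour in the columns $a+1,\dots,c-1$ joins row $y-1$ to row $y'+1$.
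\end{itemize}
The {\em black lifetime} of an interval $I$ is
\[ u(I):=\log\min\big\{T\in\{1,2,\dots\}:\Pq(I\times[0,T]\text{ has a white horizontal crossing})\ge\tfrac12\big\}. \]
The {\em white lifetime} $v(I)$ is defined with the colours exchanged. Both increase with $I$, and both lie between $0$ and $C|I|$, where $|I|$ is the length of $I$. For $I=[a,c]$ they depend only on the stripes that meet $[a,c)$. By considering disjoint vertical translates of a rectangle we see that, for $H\ge1$,
\begin{equation}\label{eq:basic}
1-2\cdot2^{-He^{-u(I)}/2}\le\Pq\big(I\times[0,H]\text{ has a white horizontal crossing}\big)\le4He^{-u(I)}.
\end{equation}
The same holds for black crossings and $v$. For a real function $S$ we put
\[ \rise(S,I):=\max\{S(y)-S(x):x\le y\text{ in }I\},\qquad\fall(S,I):=\rise(-S,I). \]

We need three results from the literature. The first is a weak form of Conjecture~1 of Kozma and Nitzan~\cite{KN}. It was proved in 2026; see~\cite{Lean} for the original formal proof and~\cite{BR,Gouere} for expositions.

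\begin{theorem}[Kozma--Nitzan inequality]\label{thm:KN}
Consider independent bond percolation on a finite graph, with arbitrary edge probabilities. For all non-empty sets of vertices $O,A,B$,
\[ \Pq(O\lr B)\ge\Pq(O\lr A)-\max_{a\in A}\Pq(a\not\lr B). \]
\end{theorem}

\noindent It is usually stated for single vertices $O$ and $B$. The version above follows by contracting each of these sets to a vertex.

\begin{theorem}[Sakhanenko~\cite{Sakh}]\label{thm:Sakh}
Let $q>2$, and let $Y_1,\dots,Y_k$ be independent with mean zero and finite $q$-th moments. They can be coupled with independent centred Gaussians $Y_1',\dots,Y_k'$ of the same variances so that
$\Ee\max_j|\sum_{i\le j}(Y_i-Y_i')|^q\le C_q\sum_i\Ee|Y_i|^q$.
\end{theorem}

Let $W$ be a two-sided Brownian motion and let $h>0$. A point is an {\em $h$-minimum} if it minimises $W$ on an interval at both of whose endpoints $W$ is higher by at least $h$, and {\em $h$-maxima} are defined analogously. Almost surely these points form a discrete, alternating sequence~\cite{NP}. The intervals between consecutive ones are the ascending and descending {\em $h$-slopes}. On an ascending $h$-slope, $W$ takes its minimum and maximum at the endpoints, its rise is at least $h$ and its fall is at most $h$. When $h$ passes the height of a slope, that slope merges with its two neighbours. Let $k(h_0,h_1)$ be the number of times that the slope containing $0$ changes type as $h$ runs through $[h_0,h_1]$. Its law depends only on $h_1/h_0$. The following formula was predicted in~\cite{LMF}.

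\begin{theorem}[Cheliotis~\cite{Chel}]\label{thm:Chel}
For $z\in[0,1]$ and $x\ge1$ we have $\Ee z^{k(1,x)}=c_1(z)x^{\lambda_1(z)}+c_2(z)x^{\lambda_2(z)}$, where $\lambda_{1,2}(z)=(-3\pm\sqrt{5+4z})/2$, the coefficients do not depend on $x$, and $c_1(0)>0$.
\end{theorem}

\noindent Taking $z=0$, and then letting $z\downarrow0$ in $\Pee(k\le1)\le z^{-1}\Ee z^k$, we obtain
\begin{equation}\label{eq:chel}
\Pee\big(k(1,x)=0\big)=x^{-\beta+o(1)},\qquad\Pee\big(k(1,x)\le1\big)=x^{-\beta+o(1)}.
\end{equation}

\section{Three inequalities for lifetimes\label{sec:three}}

In this section and the next the stripes are fixed and arbitrary. We also fix an interval $\Lambda$ of length $\ell\ge2$. For a column $m\in\Lambda$, consider the largest integer $T\ge1$ such that, with $\Pq$-probability at least $1/(4\ell)$, a white path in $\Lambda\times\Zed$ joins $(m,0)$ to row $T$ or row $-T$. Let $\gw(m):=\log T$, or $\gw(m):=0$ if there is no such $T$. Define $\gb(m)$ in the same way for black.

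\begin{proposition}\label{prop:three}
There is an $E=C\log\ell$ such that, for all $I=[a,c]\subseteq\Lambda$ and $m\in I$,
\begin{enumerate}
\item[{\bf(P1)}] $u(I)\ge u[a,m]+u[m,c]-v(I)-E$;
\item[{\bf(P2)}] $u(I)\le\max\big\{u[a,m],\ u[m,c],\ u[a,m]+u[m,c]-\gw(m)\big\}+E$;
\item[{\bf(P3)}] $\max_{m'\in I}\gw(m')\ge v(I)-E$.
\end{enumerate}
The same inequalities hold with the colours exchanged.
\end{proposition}

\begin{proof}
Put $T_0:=e^{u(I)}$, $T_1:=e^{u[a,m]}$ and $T_2:=e^{u[m,c]}$. All three are at most $e^{C\ell}$. Put $L:=\lceil C_1\ell\rceil$, where $C_1$ is a large constant. Parts (P1) and (P2) are trivial if $m\in\{a,c\}$, so we assume that $a<m<c$ when proving them.

\smallskip
{\em Proof of (P1).} Let $H:=Le^{v(I)}$. If $\min(T_1,T_2)\le H$, then $T_0\ge\max(T_1,T_2)\ge T_1T_2/H$ and we are done. So we may assume that $T_0>H$. By~\eqref{eq:basic}, with probability at least $3/4$ all the rectangles $I\times[kH,(k+1)H]$ with $0\le k\le T_0/H+1$ have black horizontal crossings. Suppose that this happens and that $I\times[0,T_0]$ has a white horizontal crossing. We may take the latter to meet the two outer columns only in its endpoints. By (D2), it lies in $I\times[kH,(k+2)H]$ for some $0\le k\le T_0/H$. In that window it crosses both $[a,m]$ and $[m,c]$, and these two events are independent. Hence~\eqref{eq:basic} gives
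\[ \frac14\le\frac{2T_0}H\cdot\frac{8H}{T_1}\cdot\frac{8H}{T_2}, \]
which implies (P1).

\smallskip
{\em Proof of (P3).} Let $T:=e^{v(I)}$; we may assume that $T\ge10$. By (D1), the rectangle $I\times[0,T-1]$ has a white vertical crossing with probability at least $1/2$. This crossing meets row $\lfloor T/2\rfloor$ in one of at most $2\ell$ columns. So one of these columns has $\gw\ge\log\lfloor T/2\rfloor$.

\smallskip
{\em Proof of (P2).} All paths below are white. By symmetry we may assume that $T_1\ge T_2$. Let $T:=\min(T_2,e^{\gw(m)})$. It suffices to show that $T_0\le\ell^CT_1T_2/T$.

Let $\tau(y)$ be the probability that $(m,0)\lr(m,y)$ in $\Lambda\times[-2T,2T]$. Put $s:=1/(256\ell^3)$ and $A_0:=\{y:|y|<T,\ \tau(y)\ge s\}$. We first show that
\begin{equation}\label{eq:A0}
|A_0|\ge sT.
\end{equation}
This is clear if $T=1$. Otherwise, consider the vertices $(m,y)$ with $0\le y<T$ that are joined in $\Lambda\times\Zed$ to a row at distance $T$. Their expected number is at least $T/(4\ell)$. The cluster of such a vertex in $\Lambda\times[-T,2T]$ meets row $0$ or row $T$, so they lie in at most $4\ell$ clusters. By the Cauchy--Schwarz inequality, the expected number of ordered pairs of them in a common cluster is at least $T^2/(4\ell)^3$. Thus $\sum_{|y|<T}\tau(y)\ge4sT$, and~\eqref{eq:A0} follows.

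Next, let $A:=\{m\}\times[0,LT_2]$. There is a set $B\subseteq\{m\}\times[-T,LT_2+T]$ of size at most $\ell^CT_2/T$ that meets $\{m\}\times(y+A_0)$ for every $(m,y)\in A$. Indeed, by~\eqref{eq:A0} and because $|A|\le e^{C\ell}$, a random set of density $\min\{1,C\ell/(sT)\}$ has both properties with positive probability. We apply Theorem~\ref{thm:KN} in $\Lambda\times[-3T,LT_2+3T]$, with column $c$ as the set $O$. Every vertex of $A$ is joined to $B$ with probability at least $s$, and $\Pq(O\lr A)\ge1-2\cdot2^{-L/2}\ge1-s/2$ by~\eqref{eq:basic}. So $\Pq(O\lr B)\ge s/2$. A union bound over $B$ and vertical translation invariance give
\[ \rho:=\Pq\big((m,0)\text{ is joined to column $c$ in }\Lambda\times[-2LT_2,2LT_2]\big)\ge\frac s{2|B|}\ge\ell^{-C}\,\frac T{T_2}. \]

Finally, we apply Theorem~\ref{thm:KN} in $\Lambda\times[-2LT_2,LT_1+2LT_2]$. This time $O$ is column $a$, $A=\{m\}\times[0,LT_1]$, and $B$ is column $c$. If $C_1$ is large enough then $\Pq(O\lr A)\ge1-2\cdot2^{-L/2}\ge1-\rho/2$. Hence $\Pq(O\lr B)\ge\rho/2$. A path from $O$ to $B$ contains a horizontal crossing of $I$ in a window of height at most $5LT_1$. So~\eqref{eq:basic} gives $\rho/2\le20LT_1/T_0$, as required.
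\end{proof}

Since $\gw\ge0$, part (P2) implies that
\begin{equation}\label{eq:subadd}
u[a,c]\le u[a,m]+u[m,c]+E,
\end{equation}
and likewise for $v$. In particular, moving an endpoint by one changes a lifetime by $O(E)$.

\section{Approximating the lifetimes by a potential\label{sec:potential}}

A real function $S$ on the columns of $\Lambda$ is a {\em potential with error $\delta$} if
\[ |u(I)-\rise(S,I)|\le\delta\quad\text{and}\quad|v(I)-\fall(S,I)|\le\delta\qquad\text{for all }I\subseteq\Lambda. \]
Let $\Delta(\Lambda)$ be the least possible error. For $h>0$, let $b(h)$ be the least number of intervals, called {\em blocks}, into which $\Lambda$ can be cut so that $\min(u,v)\le h$ on each block. We put $b(h)=\infty$ if this cannot be done.

\begin{proposition}\label{prop:pot}
For every $h>0$ we have $\Delta(\Lambda)\le C\big(h+b(h)^2\log\ell\big)$.
\end{proposition}

The proof reduces the proposition to the following lemma, which is proved in Appendix~\ref{app:comb}. Call $(i,j)$ a {\em range} if $1\le i\le j\le N$ and $j-i$ is even. Call a range $(k,k')$ a {\em subrange} of $(i,j)$ if $i\le k\le k'\le j$ and $k-i$ is even.

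\begin{lemma}\label{lem:comb}
Let $f\ge0$ be a function on ranges that does not increase on passing to a subrange, and let $e\ge0$. Suppose that for every range with $i<j$, writing $F:=f(i+1,j-1)$, the following hold.
\begin{enumerate}
\item[{\bf(Q1)}] For every subrange $(k,k')$ of $(i+1,j-1)$ we have $f(i,j)\ge f(i,k-1)+f(k'+1,j)-F-e$.
\item[{\bf(Q2)}] For some $i<k<j$ with $k-i$ odd we have
\[ f(i,j)\le\max\{f(i,k-1),\ f(k+1,j),\ f(i,k-1)+f(k+1,j)-F\}+e. \]
\end{enumerate}
Put $\Sigma(i,j):=\sum_{k=i}^j(-1)^{k-i}f(k,k)$. Then $f(i,j)$ is within $eN^2$ of the maximum of $\Sigma$ over the subranges of $(i,j)$.
\end{lemma}

\begin{proofof}{Proposition~\ref{prop:pot}}
We write $x\lesssim y$ if $x\le y+O(E)$. Every statement below also holds with the colours exchanged. Put $\ub:=(u-h)_+$ and $\vb:=(v-h)_+$. By (P1), for all $a\le m\le c$,
\begin{equation}\label{eq:b1}
\ub[a,c]\gtrsim\ub[a,m]+\ub[m,c]-\vb[a,c].
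\end{equation}
(If one of the first two terms on the right vanishes, use monotonicity instead.) If $\gw(m)\ge h$, then (P2) gives
\begin{equation}\label{eq:b2}
\ub[a,c]\lesssim\max\big\{\ub[a,m],\ \ub[m,c],\ \ub[a,m]+\ub[m,c]-(\gw(m)-h)\big\}\le\ub[a,m]+\ub[m,c].
\end{equation}

{\em Marks and runs.} By (P3), the columns with $\gw\ge h$ meet every interval with $\vb>E$. Choose an inclusion-minimal set of such columns that still has this property, and call them {\em white marks}. Choose {\em black marks} in the same way. By~\eqref{eq:subadd},
\begin{equation}\label{eq:nomark}
\vb(I)\lesssim0\quad\text{if there is no white mark in the interior of }I.
\end{equation}
List all marks from left to right, putting black first in case of a tie. The list splits into maximal {\em runs} of one colour, which we number $1,\dots,N$. If $N=0$ we can take $S=0$, so assume that $N\ge1$.

By minimality, each white mark lies in an interval with $v>h$ that contains no other white mark. Hence a block that contains three white marks has $v>h$. So every block contains at most two marks of one of the colours, and therefore meets at most five runs. Thus $N\le5b(h)$.

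Let $G_k$ be the interval from the last mark of run $k-1$ to the first mark of run $k+1$. If one of these runs does not exist, we use the corresponding endpoint of $\Lambda$. Let $G_{i,j}$ be the interval from the left end of $G_i$ to the right end of $G_j$, where the indices $0$ and $N+1$ are read as $1$ and $N$. For a range $(i,j)$, put $f(i,j):=\ub(G_{i,j})$ if run $i$ is black, and $f(i,j):=\vb(G_{i,j})$ if it is white.

Suppose that run $i$ is black. The interval $G_{i-1,j+1}$ is obtained from $G_{i,j}$ by attaching, at white marks, at most two intervals without black marks in their interiors. So~\eqref{eq:b2} and~\eqref{eq:nomark} give
\begin{equation}\label{eq:wide}
\ub(G_{i-1,j+1})\lesssim f(i,j).
\end{equation}

{\em The hypotheses of Lemma~\ref{lem:comb}.} We check these with $e=O(E)$. Let run $i$ be black, let $i<j$, and write $G_{i,j}=[a,c]$. The white version of~\eqref{eq:wide} says that $\vb[a,c]\lesssim F$. So (Q1) follows from~\eqref{eq:b1}, with $m$ the right end of $G_{k-1}$.

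For (Q2), let $C_2$ be a large constant. It suffices to find a column $m\in[a,c]$ with $\gw(m)\ge h$ and $\gw(m)-h\gtrsim F$, and a white run $k$ with $i<k<j$, such that
\begin{equation}\label{eq:goal}
\ub[a,m]\lesssim f(i,k-1)\quad\text{and}\quad\ub[m,c]\lesssim f(k+1,j).
\end{equation}
Indeed, we can then apply~\eqref{eq:b2}. If $F\le C_2E$, let $m$ be a mark of run $i+1$. Otherwise use (P3) to choose $m\in G_{i+1,j-1}$ with $\gw(m)-h\ge F-E$. If $m\in G_k$ for a white run $k$ with $i<k<j$, then~\eqref{eq:goal} follows from~\eqref{eq:wide}.

In the remaining case $F>C_2E$, and $m\in G_l=[y,y']$ for a black run $l$ with $i<l<j$. Since $\vb(G_l)\lesssim0$, comparing~\eqref{eq:b1} with~\eqref{eq:b2} on $G_l$ shows that
\[ \min\big\{\ub[y,m],\ \ub[m,y'],\ \gw(m)-h\big\}\lesssim0. \]
The implied constant does not depend on $C_2$. So for large $C_2$ one of the first two terms is $O(E)$, say the first. We take $k=l-1$. As $y$ is a white mark, \eqref{eq:b2} and~\eqref{eq:wide} give $\ub[a,m]\lesssim\ub[a,y]\lesssim f(i,k-1)$. Also $[m,c]\subseteq G_{l,j}$. This proves~\eqref{eq:goal}, and hence (Q2).

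{\em The potential.} For $J\subseteq\Lambda$ put
\[ Z(J):=\sum_{k\text{ black}}\ub(G_k\cap J)-\sum_{k\text{ white}}\vb(G_k\cap J), \]
where empty intervals contribute zero. The argument so far applies equally to $J$ with the marks that it contains, and then $G_k$ is replaced by $G_k\cap J$. Runs without a mark in $J$ contribute $O(E)$ to $Z(J)$, by~\eqref{eq:nomark}. So Lemma~\ref{lem:comb}, applied from the first to the last black run of $J$, gives $Z(J)\le\ub(J)+O(EN^2)$. (If $J$ has no black run, this is immediate.) Conversely, let $I\subseteq\Lambda$. If $I$ contains no black mark then $\ub(I)\lesssim0$. Otherwise~\eqref{eq:wide} and the lemma, applied in $I$, provide a range $(k,k')$ such that $J=G_{k,k'}\cap I$ satisfies $Z(J)\ge\ub(I)-O(EN^2)$. Thus
\begin{equation}\label{eq:Z}
\ub(I)=\max_{J\subseteq I}Z(J)+O(EN^2),\qquad\vb(I)=\max_{J\subseteq I}\big(-Z(J)\big)+O(EN^2).
\end{equation}
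If run $k$ is black then $v(G_k)\le h+O(E)$. By (P1) and~\eqref{eq:subadd}, $\ub$ is therefore additive on subintervals of $G_k$, up to $O(h+E)$. Each column lies in the interior of at most two of the $G_k$. So $Z[a,c]=Z[a,m]+Z[m,c]+O(h+E)$ for all $a\le m\le c$. Let $a_0$ be the left end of $\Lambda$, and put $S(x):=Z[a_0,x]$. By~\eqref{eq:Z}, this is a potential with error $O(h+EN^2)$.
\end{proofof}

The potential is almost unique. The proof of the next lemma is in Appendix~\ref{app:unique}.

\begin{lemma}\label{lem:unique}
If $S,S'$ are potentials on $\Lambda$ with error $\delta\le H$, then their increments over any subinterval differ by at most $6H+4\delta\,b(H)$.
\end{lemma}

For each interval $J$ we choose a potential $S_J$ on $J$ with error $\Delta(J)$, by a fixed rule that looks only at the lifetimes of the subintervals of $J$. Let $X(J)$ be the increment of $S_J$ over the whole of $J$, and put
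\[ D(\Lambda):=\Delta(\Lambda)+\max_{[x,y]\subseteq\Lambda}\big|X[x,y]-\big(S_\Lambda(y)-S_\Lambda(x)\big)\big|. \]
The restriction of $S_\Lambda$ to $J$ is a potential with error $\Delta(\Lambda)$. So Lemma~\ref{lem:unique} gives
\begin{equation}\label{eq:D}
D(\Lambda)\le C\big(H+\Delta(\Lambda)\,b(H)\big)\quad\text{for all }H\ge\Delta(\Lambda).
\end{equation}
Comparing with the zero function shows that $\Delta(J)\le\max(u,v)(J)$. Hence $|X(J)|\le2\max(u,v)(J)$ and $D(\Lambda)\le C\ell$.

\section{The potential in a random environment\label{sec:random}}

Until the end of the proof of Corollary~\ref{cor:mu} we rescale. The interval $[xM,yM]$ is written as $[x,y]$, and $u,v,S,X,\Delta,D,h,H$ are all divided by $M$. On $n$ stripes, the factor $\log\ell$ in Proposition~\ref{prop:pot} becomes $\log(nM)/M\le C\log(2n)$. We write $D_n:=D[0,n]$ and $X_k:=X[0,2^k]$, and $\sd$ denotes the standard deviation. Quantities that belong to disjoint sets of stripes are independent.

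\begin{lemma}\label{lem:one}
Let $M$ be large. On a single stripe $\min(u,v)\le C(\log M)/M$. The value $x_+$ of $X$ on a dark stripe lies in $[c,C]$, and its value $x_-$ on a light stripe lies in $[-C,-c]$.
\end{lemma}

\begin{proof}
In a dark stripe the white edges are subcritical, so their connection probabilities decay exponentially~\cite{Kesten}. A union bound gives $u\ge c$. Together with (D1), it also shows that a black horizontal crossing is likely within $C\log M$ rows. So $v\le C(\log M)/M$, and then $\Delta\le C(\log M)/M$ by Proposition~\ref{prop:pot}. The increment of a function is at least its rise minus twice its fall, so $x_+\ge c$. The upper bound is trivial, and light stripes are treated in the same way.
\end{proof}

\begin{proposition}\label{prop:ind}
For every $\eps\in(0,1]$ there is an $M_0$ such that, for all $M\ge M_0$, $p\in[0,1]$ and $n\ge1$,
\[ \|D_n\|_2\le\eps n^{0.48}\qquad\text{and}\qquad\Pee_p\big(D_n>n^{0.48}\big)\le Ce^{-n^c}. \]
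\end{proposition}

We first record what the first bound implies. Suppose that it holds for all $n\le\lambda=2^K$. For $k<K$ we have
\begin{equation}\label{eq:rec}
X_{k+1}=X[0,2^k]+X[2^k,2^{k+1}]+e_k,\qquad\|e_k\|_2\le3\eps\,2^{0.48(k+1)}.
\end{equation}
Writing $m_k:=2^{-k}\Ee X_k$, we deduce that for $k\le K$,
\begin{equation}\label{eq:moments}
\sd(X_k)\le C2^{k/2},\qquad|\Ee X_k-2^km_K|\le C\eps\,2^{0.48k}.
\end{equation}

\begin{claim}\label{clm:tail}
Suppose in addition that $\Ee X_k\ge-C2^{0.48k}$ for all $k\le K$. Then for every $\eta\in(0,1)$,
\[ \Pee_p\big(v[0,\lambda]>\lambda^{1/2+\eta}\big)\le C_\eta\exp(-\lambda^{\eta/2}). \]
If instead $\Ee X_k\le C2^{0.48k}$ for all $k\le K$, the same bound holds for $u$.
\end{claim}

\begin{proof}
Let $Y_k$ be the maximum of $(-X(J))_+$ over the $2^{K-k}$ dyadic intervals $J\subseteq[0,\lambda]$ of length $2^k$. Then $\Ee Y_k\le2^{(K-k)/2}\sd(X_k)+C2^{0.48k}\le C\sqrt\lambda$. Every subinterval of $[0,\lambda]$ is a union of at most two dyadic intervals of each length and at most two parts of stripes. Applying the definition of $D_\lambda$ to each piece, we find that
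\[ v[0,\lambda]\le2\sum_{k\le K}Y_k+C(K+1)(D_\lambda+1). \]
So $\Pee_p(v[0,\lambda]>t)\le1/2$ for $t:=C\sqrt\lambda\log(2\lambda)$.

Now put $y_0:=0$, and let $y_{i+1}$ be the first stripe boundary with $v[y_i,y_{i+1}]>t$. Each gap $y_{i+1}-y_i$ is at most $\lambda$ with conditional probability at most $1/2$. So $\Pee_p(y_j\le\lambda)\le2^{-j}$. If $y_j>\lambda$, then~\eqref{eq:subadd} gives $v[0,\lambda]\le j(t+C\log(2\lambda))$. Taking $j$ of order $\lambda^\eta/\log(2\lambda)$ proves the claim.
\end{proof}

\begin{proofof}{Proposition~\ref{prop:ind}}
We use induction on $n$. We shall choose $n_0=n_0(\eps)$ below, independently of $M$ and $p$. For $n\le n_0$, Lemma~\ref{lem:one} gives $b(h)\le n$ whenever $h\ge C(\log M)/M$. By Proposition~\ref{prop:pot} and~\eqref{eq:D}, we then have $D_n\le Cn^3\log(nM)/M$. This is at most $\eps$ once $M$ is large.

Let $n>n_0$. Choose powers of two $\lambda_1\in(\frac12n^{4/5},n^{4/5}]$ and $\lambda_2\in(\frac12n^{14/15},n^{14/15}]$. By~\eqref{eq:moments}, one of the two cases of Claim~\ref{clm:tail} applies to each $\lambda_i$, according to the sign of the corresponding $m_K$. We take $\eta=0.005$, and put $h:=n^{0.404}$ and $H:=n^{0.472}$. Then $h\ge\lambda_1^{0.505}$ and $H\ge\lambda_2^{0.505}$. Cutting $[0,n]$ into blocks of length $\lambda_1$, and then into blocks of length $\lambda_2$, we see that
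\[ b(h)\le3n^{1/5}\qquad\text{and}\qquad b(H)\le3n^{1/15} \]
except with probability $Ce^{-n^c}$. When these bounds hold, Proposition~\ref{prop:pot} gives $\Delta\le Cn^{0.404}\le H$, and~\eqref{eq:D} gives
\[ D_n\le C\big(n^{0.472}+n^{0.404+1/15}\big)\le Cn^{0.472}. \]
Since $D_n\le Cn$ always, it follows that $\|D_n\|_2\le Cn^{0.472}$. The constants here do not depend on $\eps$, $M$ or $p$. So both assertions follow if $n_0$ is large enough.
\end{proofof}

\begin{corollary}\label{cor:mu}
Let $M$ be large. There are numbers $\mu(p)$ and $\sigma(p)$ such that, for all $p$ and $k$,
\begin{equation}\label{eq:musigma}
\big|\Ee X_k-\mu(p)2^k\big|\le C2^{0.48k},\qquad\big|\sd(X_k)-\sigma(p)2^{k/2}\big|\le C2^{0.48k}.
\end{equation}
There is a $\kappa>0$ such that $\mu$ has a unique zero $p_*$ in $(\kappa,1-\kappa)$. Moreover $\sigma(p_*)>0$, and $\mu(p)\ge c(p-p_*)$ for $p_*\le p\le1-\kappa$. If $q_-+q_+=1$ then $p_*=1/2$.
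\end{corollary}

\begin{proof}
By~\eqref{eq:rec}, the sequences $m_k$ and $2^{-k/2}\sd(X_k)$ converge at the stated rates. Let $R_k$ be the difference between $X_k$ and the sum of the values of $X$ on its $2^k$ stripes. We iterate~\eqref{eq:rec}, noting that the errors made at any one level are independent. This gives
\[ |\Ee R_k|\le C\eps2^k,\qquad\sd(R_k)\le C\eps2^{k/2}. \]
So $\mu(p)=px_++(1-p)x_-+O(\eps)$ and $\sigma(p)=\sqrt{p(1-p)}\,(x_+-x_-)+O(\eps)$. By Lemma~\ref{lem:one} we can choose $\kappa$, and then $\eps$, depending only on $q_\pm$, so that $\mu(\kappa)<0<\mu(1-\kappa)$ and $\sigma\ge c$ on $[\kappa,1-\kappa]$. If $N_k$ is the number of dark stripes in $[0,2^k]$, then on this interval
\[ \frac{dm_k}{dp}=\frac{{\rm Cov}(X_k,N_k)}{2^kp(1-p)}=x_+-x_-+O(\eps/\sqrt\kappa). \]
For small $\eps$ this lies between two positive constants. So $\mu$ is continuous on $[\kappa,1-\kappa]$ and increases at rate at least $c$.

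Suppose that $q_-+q_+=1$. In the original, unscaled coordinates of the plane, the map $(x,y)\mapsto(-x-\frac12,y+\frac12)$ takes the dual lattice to $\Zed^2$, and it takes the edges of a stripe to the edges of a stripe. It exchanges the colours and the two kinds of stripe. So $u[0,n]$ and $v[0,n]$ have the same law at $p=1/2$. If $\mu(1/2)>0$, then $u[0,2^k]\ge X_k-D_{2^k}$ grows linearly in $2^k$, while $v[0,2^k]$ does not, by Claim~\ref{clm:tail}. This is impossible, and $\mu(1/2)<0$ is excluded in the same way.
\end{proof}

From now on $M$ is fixed, constants may depend on it, and we return to the original units. By~\eqref{eq:musigma}, Claim~\ref{clm:tail} bounds $v$ at all scales when $\mu(p)\ge0$. At $p_*$ it bounds both lifetimes.

\begin{proposition}\label{prop:couple}
Let $p=p_*$ and $A>0$. The stripes can be coupled with a two-sided Brownian motion $W$, of some variance $\sigma^2>0$ that does not depend on $A$, so that the following holds. For every $r\ge2$, with probability at least $1-C_Ar^{-A}$, all real intervals $I\subseteq[-r,r]$ satisfy
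\begin{equation}\label{eq:couple}
|u(I)-\rise(W,I)|\le r^{0.499},\qquad|v(I)-\fall(W,I)|\le r^{0.499}.
\end{equation}
Here, in $u(I)$ and $v(I)$, the endpoints of $I$ may be moved to any integers within distance two.
\end{proposition}

\begin{proof}
Put $\sigma^2:=M\sigma(p_*)^2$. For $j\ge0$, cut each of $\pm[2^jM,2^{j+1}M]$ into $2^{\lfloor j/100\rfloor}$ equal {\em pieces}. The two stripes next to $0$ are also pieces. A piece $J$ of generation $j$ has length of order $2^{0.99j}$. By Claim~\ref{clm:tail} with $\eta=0.001$, we have $\|X(J)\|_q\le C_q2^{0.496j}$ for every $q$.

Apply Theorem~\ref{thm:Sakh} to the variables $X(J)-\Ee X(J)$, separately in each generation and on each side of $0$. In generation $j$, their partial sums then stay within $2^{0.497j}$ of the Gaussian ones, except with probability $C_q2^{j/100-qj/1000}$. We take $q$ so large that this is at most $C_A2^{-4Aj}$. Rescale each Gaussian to have variance $\sigma^2|J|$, and let $W$ have these increments over the pieces.

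Let $\Lambda=[-2^KM,2^KM]$ be the smallest interval of this form that contains $[-r-2,r+2]$. It consists of $O(r^{0.01})$ pieces. We compare $S_\Lambda-S_\Lambda(0)$ with $W$. Except with probability $C_Ar^{-A}$, all of the following bounds hold.
\begin{itemize}
\item We have $D(\Lambda)=O(r^{0.48})$. So replacing the increments of $S_\Lambda$ over the pieces by the values $X(J)$ causes a total error $O(r^{0.49})$.
\item By~\eqref{eq:musigma}, subtracting the means causes an error $O(r^{0.49})$. So does rescaling the Gaussians, since the corrections have total variance $O(r^{0.97})$.
\item Each generation with $2^j\ge r^{1/4}$ has coupling error $O(r^{0.497})$. The earlier generations contribute $O(r^{1/4})$ in total, since $|X(J)|\le C|J|$.
\item On each piece, $S_\Lambda$ and $W$ oscillate by $O(r^{0.496})$. For $S_\Lambda$ this follows from Claim~\ref{clm:tail} and the bound on $D(\Lambda)$.
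\end{itemize}
So the two functions differ by $O(r^{0.497}\log r)$ on $\Lambda$, and~\eqref{eq:couple} follows for large $r$. Small $r$ are covered by increasing $C_A$.
\end{proof}

\section{The proofs of Theorems~\ref{thm:main} and~\ref{thm:cross}\label{sec:proofs}}

Let $I$ be an interval, let $J_1,J_2\subseteq I$ lie to the left and to the right of the origin, and let $H\ge1$. A {\em frame} of a given colour consists of vertical crossings of $J_i\times[-2H,2H]$ for $i=1,2$, together with horizontal crossings of $I\times[H,2H]$ and $I\times[-2H,-H]$. It contains a circuit around the origin. By~\eqref{eq:basic} and (D1),
\begin{equation}\label{eq:frame}
\Pq(\text{there is a white frame})\ge1-Ce^{-g}\quad\text{if }\ u(I)+g\le\log H\le\min_iv(J_i)-g.
\end{equation}
The same holds with the colours exchanged. Let $B_n:=[-n,n]\times[-e^{\sqrt n},e^{\sqrt n}]$.

\begin{proposition}\label{prop:arm}
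We have $\Pee_{p_*}(\Cscr\not\subseteq B_n)\le n^{-\beta/2+o(1)}$ and
\[ \Pee_{p_*}\big(\Cscr\text{ meets both }\{|x|\ge n\}\text{ and }\{|y|\ge e^{\sqrt n}\}\big)\ge n^{-\beta/2+o(1)}. \]
\end{proposition}

\begin{proof}
Fix $0<\eps\le10^{-4}$, let $n$ be large, and use the coupling of Proposition~\ref{prop:couple} with $A=1/\eps$. To absorb the coupling error we tilt $W$ slightly. Let $\phi$ be the odd function with $\phi(x)=\min(x,x^{0.4998})$ for $x\ge0$, and put $W^\pm:=W\pm\phi$. Since $\int\phi'^2<\infty$, the Cameron--Martin formula and H\"older's inequality show that
\begin{equation}\label{eq:CM}
\Pee(W^\pm\in{\mathcal E})\le C_\eps\Pee(W\in{\mathcal E})^{1-\eps},\qquad\Pee(W\in{\mathcal E})\le C_\eps\Pee(W^\pm\in{\mathcal E})^{1-\eps}
\end{equation}
for every measurable set of paths $\mathcal E$.

Put $r(h):=h^{2+\eps}$ and $g(h):=h^{0.999}$. Let $\mathcal R$ be the event that the following hold for all $h\in[n^\eps,n]$ and for both $W^+$ and $W^-$.
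\begin{enumerate}
\item[(i)] On each of $[-r(h),0]$ and $[0,r(h)]$, both the rise and the fall exceed $h$.
\item[(ii)] On each subinterval of $[-r(h),r(h)]$ of length at most $h^{2-\eps}$, the oscillation is less than $h$.
\item[(iii)] The bounds~\eqref{eq:couple} hold for all $I\subseteq[-r(h),r(h)]$, with $g(h)$ on the right-hand side.
\end{enumerate}
By standard Brownian estimates, \eqref{eq:CM} and Proposition~\ref{prop:couple}, applied at dyadic scales, we have $\Pee({\mathcal R}^c)=O(1/n)$. On $\mathcal R$, every $h$-slope of $W^\pm$ inside $[-r(h),r(h)]$ is longer than $h^{2-\eps}$. So the increment of $\phi$ over such a slope is at least
\begin{equation}\label{eq:gain}
c\,h^{2-\eps}r(h)^{-0.5002}\ge6g(h).
\end{equation}

{\em The upper bound.} Suppose that $\mathcal R$ holds and that, at some level $h\in[n^\eps,n^{1/2-\eps}]$, the slope of $W^+$ containing $0$ changes from ascending to descending. At that level its height is exactly $h$. Let $J_1,J_2$ be the two neighbouring $h$-slopes, and let $I$ be the union of all three. Then $\rise(W^+,I)=h$, so $I\subseteq[-r(h),r(h)]$ by (i). Since $\phi$ is increasing, (iii) gives $u(I)\le h+g(h)$. By (iii) and~\eqref{eq:gain}, $v(J_i)\ge h+5g(h)$. We apply~\eqref{eq:frame} with $\log H=h+2g(h)$. With $\Pq$-probability $1-O(1/n)$, a white circuit inside $B_n$ surrounds the origin.

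If there is no such level $h$, then the slope containing $0$ changes type at most once in $[n^\eps,n^{1/2-\eps}]$. By~\eqref{eq:chel} and~\eqref{eq:CM} we conclude that
\[ \Pee_{p_*}(\Cscr\not\subseteq B_n)\le n^{-(1-\eps)(1/2-2\eps)\beta+o(1)}+O(1/n). \]
Letting $\eps\to0$ proves the upper bound.

{\em The lower bound.} Put $h_0:=\lceil n^\eps\rceil$ and $h_1:=\lceil n^{1/2+\eps}\rceil$. Let $P_h$ be the $h$-slope of $W^-$ that contains $0$. These intervals increase with $h$. By~\eqref{eq:chel}, \eqref{eq:CM} and symmetry, with probability at least $n^{-\beta/(2-2\eps)+o(1)}$ the event $\mathcal R$ holds and $P_h$ is ascending for all $h\in[h_0,h_1]$. Suppose that this is so. Then $P_h\subseteq[-r(h),r(h)]$ by (i), and (iii) and~\eqref{eq:gain} give
\[ u(P_h)\ge h+5g(h),\qquad v(P_{h+1})\le h+2g(h)\qquad(h_0\le h<h_1). \]
Let $H_h:=e^{h+3g(h)}$. By~\eqref{eq:basic} and (D1), with $\Pq$-probability $1-o(1)$ the following black crossings exist for all integers $h_0\le h<h_1$: a vertical one of $P_h\times[-H_h,H_h]$, and a horizontal one of $P_{h+1}\times[-H_h,H_h]$. The horizontal crossing at level $h$ meets the vertical crossings at levels $h$ and $h+1$, so their union is connected. Also $|P_{h_1}|\ge h_1^{2-\eps}>3n$. Let $R$ be the least power of two that exceeds $n^{5\eps}$. We have shown that the increasing event
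\[ {\mathcal A}:=\big\{\text{some black cluster meets all three of }B_R,\ \{|x|\ge n\}\text{ and }\{|y|\ge e^{\sqrt n}\}\big\} \]
has probability at least $n^{-\beta/(2-2\eps)+o(1)}$.

It remains to attach the origin. For a power of two $r$, let ${\mathcal F}_r$ be the event that there is a black frame with $I=[-4r,4r]$, $J_1=[-2r,-r]$, $J_2=[r,2r]$ and $H=\lceil e^{\sqrt r}\rceil$. We claim that $\Pee_{p_*}({\mathcal F}_r)\ge c$. This is clear for bounded $r$. For large $r$, with probability bounded away from zero, $W$ rises by at least $3\sqrt r$ on each $J_i$ and falls by at most $\sqrt r/3$ on $I$. So the claim follows from Proposition~\ref{prop:couple} and~\eqref{eq:frame}.

The frames at scales $r$ and $2r$ intersect. By Harris' inequality, with probability at least $R^{-C}$ the events ${\mathcal F}_1,{\mathcal F}_2,\dots,{\mathcal F}_{2R}$ all hold and all edges in $[-4,4]\times[-6,6]$ are black. Then $\Cscr$ contains a circuit that surrounds $B_R$ and lies in $\{|x|\le8R\}$. Any cluster as in $\mathcal A$ meets this circuit. Using Harris' inequality once more, the probability in question is at least $n^{-\beta/(2-2\eps)-C\eps+o(1)}$, where $C$ does not depend on $\eps$. We let $\eps\to0$.
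\end{proof}

\begin{proofof}{Theorem~\ref{thm:main}}
Proposition~\ref{prop:arm} gives part (c) with $p_*$ in place of $p_c$. It also shows that $\theta(p_*)=0$. So, by Corollary~\ref{cor:mu} and monotonicity, it suffices to prove that $\theta(p_*+\delta)=\delta^{\beta+o(1)}$ as $\delta\downarrow0$. Put $p:=p_*+\delta$.

Let $n:=\lceil\delta^{-2}\rceil$. The event $\{\Cscr\not\subseteq B_n\}$ depends on $O(n)$ stripes. On these stripes the density of $\Pee_p$ with respect to $\Pee_{p_*}$ has bounded moments of every order. So, for every $\eps>0$, H\"older's inequality gives
\[ \theta(p)\le\Pee_p(\Cscr\not\subseteq B_n)\le C_\eps\Pee_{p_*}(\Cscr\not\subseteq B_n)^{1-\eps}\le\delta^{(1-\eps)\beta+o(1)}. \]

For the lower bound fix $0<\eps<1/2$, and consider the scales $r=2^kM$ with $r\ge\delta^{-2-\eps}$. Let $r_0$ be the smallest of them. Note that $\delta r\ge r^{1/2+\eps/5}$. We have $u\ge X-D$ on every interval, and $\mu(p)\ge c\delta$. So~\eqref{eq:musigma}, Proposition~\ref{prop:ind} and Chebyshev's inequality show that $u[r,2r]$ and $u[-2r,-r]$ both exceed $c\,r^{1/2+\eps/5}$, except with probability $C/(\delta^2r)$. By Claim~\ref{clm:tail}, $v[-4r,4r]\le r^{1/2+\eps/20}$ except with probability $O(1/r)$.

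Define ${\mathcal F}_r$ as before, but with $\log H=r^{1/2+\eps/10}$. By~\eqref{eq:frame}, $\sum_r\Pee_p({\mathcal F}_r^c)=O(\delta^\eps)$, which is less than $1/2$ for small $\delta$. If all the ${\mathcal F}_r$ hold and $\Cscr$ meets $\{|x|\ge5r_0\}$, then $\Cscr$ is infinite. By Harris' inequality, monotonicity in $p$ and Proposition~\ref{prop:arm},
\[ \theta(p)\ge\tfrac12(5r_0)^{-\beta/2+o(1)}=\delta^{(1+\eps/2)\beta+o(1)}. \]
Letting $\eps\to0$ in both bounds completes the proof.
\end{proofof}

\begin{proofof}{Theorem~\ref{thm:cross}}
Let $B$ be a standard Brownian motion. By Proposition~\ref{prop:couple}, $v[0,n]/\sqrt n$ converges in law to $\fall(\sigma B,[0,1])$. By L\'evy's theorem this has the law of $\sigma\max_{[0,1]}|B|$, which has no atoms. So~\eqref{eq:basic} shows that the crossing probability tends to $\Pee(\sigma\max_{[0,1]}|B|<s)$. The series is the classical expression for this probability.
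\end{proofof}

\section{Other models\label{sec:other}}

It is natural to ask for the same theorems when the confetti consists of disks in the plane, whose colour probabilities depend on the stripe in which they land. M\"uller's theorem~\cite{Muller} identifies the two phases that would be needed in Lemma~\ref{lem:one}. The main obstacle is (P2). Our proof of it relies on Theorem~\ref{thm:KN}, and we know of no analogue of that inequality for overlapping leaves. Once Proposition~\ref{prop:three} is available, Section~\ref{sec:potential} makes no further use of the colours.

The physics literature predicts the same exponents for every $M\ge1$. We need large $M$ to ensure that the variance $\sigma^2$ and the slope of $\mu$ at $p_c$ are positive. Whether they are positive for narrow stripes remains open.

\begin{thebibliography}{99}\small
\bibitem{ATT} D.~Ahlberg, V.~Tassion and A.~Teixeira. Sharpness of the phase transition for continuum percolation in ${\mathbb R}^2$. {\em Probab. Theory Related Fields} 172, 2018.
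\bibitem{BS} I.~Benjamini and O.~Schramm. Exceptional planes of percolation. {\em Probab. Theory Related Fields} 111, 1998.
\bibitem{BR} A.~Blanc-Renaudie. Notes on Kozma and Nitzan's proof of $\theta(p_c)=0$. arXiv:2610.10502.
\bibitem{CK} M.~Campanino and A.~Klein. Decay of two-point functions for $(d+1)$-dimensional percolation, Ising and Potts models with $d$-dimensional disorder. {\em Comm. Math. Phys.} 135, 1991.
\bibitem{Chel} D.~Cheliotis. Diffusion in random environment and the renewal theorem. {\em Ann. Probab.} 33, 2005.
\bibitem{CGH} O.~Collin, G.~Giacomin and Y.~Hu. Infinite disorder renormalization fixed point for the continuum random field Ising chain. {\em Probab. Theory Related Fields} 190, 2024.
\bibitem{DHKS} H.~Duminil-Copin, M.~Hil\'ario, G.~Kozma and V.~Sidoravicius. Brochette percolation. {\em Israel J. Math.} 225, 2018.
\bibitem{Fisher} D.~S.~Fisher. Critical behavior of random transverse-field Ising spin chains. {\em Phys. Rev. B} 51, 1995.
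\bibitem{GR} P.~P.~Ghosh and R.~Roy. Criticality and covered area fraction in confetti and Voronoi percolation. arXiv:1803.03307.
\bibitem{Gouere} J.-B.~Gou\'er\'e. On the proof of the Kozma--Nitzan conjecture. arXiv:2610.30063.
\bibitem{Hirsch} C.~Hirsch. A Harris--Kesten theorem for confetti percolation. {\em Random Structures Algorithms} 47, 2015.
\bibitem{Hoffman} C.~Hoffman. Phase transition in dependent percolation. {\em Comm. Math. Phys.} 254, 2005.
\bibitem{JI} R.~Juh\'asz and F.~Igl\'oi. Percolation in a random environment. {\em Phys. Rev. E} 66, 2002.
\bibitem{Kesten} H.~Kesten. The critical probability of bond percolation on the square lattice equals $1/2$. {\em Comm. Math. Phys.} 74, 1980.
\bibitem{KSV} H.~Kesten, V.~Sidoravicius and M.~E.~Vares. Oriented percolation in a random environment. {\em Electron. J. Probab.} 27, 2022.
\bibitem{KN} G.~Kozma and S.~Nitzan. A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality. arXiv:2401.12397.
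\bibitem{LMF} P.~Le Doussal, C.~Monthus and D.~S.~Fisher. Random walkers in one-dimensional random environments: exact renormalization group analysis. {\em Phys. Rev. E} 59, 1999.
\bibitem{Loch} R.~M.~{\L}ochowski. On a generalisation of the Hahn--Jordan decomposition for real c\`adl\`ag functions. {\em Colloq. Math.} 132, 2013.
\bibitem{MW} B.~M.~McCoy and T.~T.~Wu. Theory of a two-dimensional Ising model with random impurities I. {\em Phys. Rev.} 176, 1968.
\bibitem{Muller} T.~M\"uller. The critical probability for confetti percolation equals $1/2$. arXiv:1504.07879.
\bibitem{NP} J.~Neveu and J.~Pitman. Renewal property of the extrema and tree property of the excursion of a one-dimensional Brownian motion. {\em S\'eminaire de Probabilit\'es XXIII}, 1989.
\bibitem{OpenAI} OpenAI. Cardy's formula for critical Poisson--Voronoi percolation. Preprint, 2026, \texttt{github.com/openai/math}.
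\bibitem{Sakh} A.~I.~Sakhanenko. Estimates in the invariance principle. {\em Trudy Inst. Mat. (Novosibirsk)} 5, 1985.
\bibitem{SM} T.~Senthil and S.~N.~Majumdar. Critical properties of random quantum Potts and clock models. {\em Phys. Rev. Lett.} 76, 1996.
\bibitem{Smirnov} S.~Smirnov. Critical percolation in the plane: conformal invariance, Cardy's formula, scaling limits. {\em C. R. Acad. Sci. Paris} 333, 2001.
\bibitem{Lean} $\theta(p_c)=0$ for Bernoulli bond percolation on $\Zed^d$ in all dimensions $d\ge2$, in Lean 4/Mathlib. Formal proof, 2026, \texttt{github.com/anthropics/formal-math}.
\end{thebibliography}

\appendix

\section{The proof of Lemma~\ref{lem:comb}\label{app:comb}}

The {\em size} of a range $(i,j)$ is $j-i+1$. We prove by induction on the size $n$ of $(i,j)$ that
\begin{enumerate}
\item[(a)] $f(i,j)\ge\Sigma(i,j)-en^2$;
\item[(b)] $f(i,j)\le\Sigma(k,k')+e(n'^2+n-n')$ for some subrange $(k,k')$, of size $n'$ say.
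\end{enumerate}
These imply the lemma, since $f$ is monotone and $n'^2+n-n'\le n^2$. Both are trivial for $n=1$, so let $n\ge3$.

For (a), apply (b) to $(i+1,j-1)$. This gives a subrange $(k,k')$, of size $n_2$ say, with $F\le\Sigma(k,k')+e(n_2^2+n-2-n_2)$. Let $n_1,n_3\ge1$ be the sizes of $(i,k-1)$ and $(k'+1,j)$, so that $n=n_1+n_2+n_3$. By (Q1), and by (a) for these two ranges,
\[ f(i,j)\ge\Sigma(i,j)-e\big(n_1^2+n_2^2+n_3^2+n_1+n_3-1\big)\ge\Sigma(i,j)-en^2. \]

For (b), take $k$ as in (Q2). If the maximum there is $f(i,k-1)$ or $f(k+1,j)$, we apply (b) to that range. Its size is at most $n-2$, which absorbs the extra error $e$. Otherwise we apply (b) to both ranges. We obtain subranges $(k_1,k_1')$ and $(k_3,k_3')$, of sizes $n_1$ and $n_3$ say. The range $(k_1'+1,k_3-1)$ between them is a subrange of $(i+1,j-1)$, of some size $n_2\ge1$. By monotonicity and (a), we have $F\ge\Sigma(k_1'+1,k_3-1)-en_2^2$. With $n':=n_1+n_2+n_3$, it follows that
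\[ f(i,j)\le\Sigma(k_1,k_3')+e\big(n_1^2+n_2^2+n_3^2+n-n_1-n_3\big)\le\Sigma(k_1,k_3')+e(n'^2+n-n'). \]
This completes the induction.\hspace*{\fill}$\blacksquare$

\section{The proof of Lemma~\ref{lem:unique}\label{app:unique}}

We use the truncated variations studied by {\L}ochowski~\cite{Loch}. Fix a subinterval $[a,c]$ of $\Lambda$, and put
\[ U(S):=\max\sum_i\big(S(y_i)-S(x_i)-3H\big). \]
The maximum is over all finite, possibly empty, sequences $a\le x_1\le y_1\le x_2\le y_2\le\dots\le c$. Take an optimal family of intervals for $U(-S)$. The complementary intervals, of which there is one more, are admissible for $U(S)$. This shows that $U(S)\ge U(-S)+S(c)-S(a)-3H$. Applying the same argument to $-S$, we get
\begin{equation}\label{eq:TV}
\big|U(S)-U(-S)-\big(S(c)-S(a)\big)\big|\le3H.
\end{equation}

Now take an optimal family for $U(S)$ with as few intervals as possible. Then $S(y_i)-S(x_i)>3H$, since otherwise we could drop the $i$-th interval. Also $S(y_i)-S(x_{i+1})>3H$, since otherwise we could merge two intervals. As $\delta\le H$, both lifetimes of $[x_i,x_{i+1}]$ exceed $H$. So this interval has a boundary between blocks in its interior, and hence the family has at most $b(H)$ members. On each member, the rise of $S'$ is at least $S(y_i)-S(x_i)-2\delta$. Therefore $U(S')\ge U(S)-2\delta\,b(H)$. The same holds with $S$ and $S'$ exchanged, and for $-S$ and $-S'$. Together with~\eqref{eq:TV}, this proves the lemma.\hspace*{\fill}$\blacksquare$

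\end{document}
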